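\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{question*}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cqfd}{\hfill$\square$\medskip}

\begin{document}

\title{An $h$-principle in the complement of Lagrangian barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

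\begin{abstract}
Removing a Lagrangian barrier is known to make symplectic capacities small. We prove, in all dimensions and for arbitrary manifolds, that a suitable barrier removes every embedding obstruction except topology and volume. A formal symplectic embedding of a compact manifold with boundary into a connected manifold of the same dimension and of larger volume becomes a genuine one after deleting a compact set covered by finitely many Lagrangian submanifolds.
\end{abstract}

\maketitle

\section{Introduction}

Symplectic embeddings between manifolds of the same dimension meet obstructions of three kinds. Some are topological, and one is the volume. The others, discovered by Gromov \cite{gromov2}, are responsible for non-squeezing, for packing inequalities and for exotic structures on $\R^{2n}$. Biran \cite{biran} found that obstructions of this third kind may depend on very thin sets: deleting the Lagrangian skeleton of a polarization of high degree leaves a manifold of small Gromov width. He called such sets \emph{barriers} (see \cite{gathercole} for recent work on these widths). In \cite{opshtein}, Opshtein proves that the same skeleta bound the Lagrangian capacity, that their lifts to prequantization bundles are Legendrian barriers, and suggests that the complement of a barrier may be small for every invariant. The model for this expectation is a four-dimensional result of Opshtein and Schlenk, which answers a question of Sackel, Song, Varolgunes and Zhu \cite{ssvz}:

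\begin{thm*}[\cite{opsc}]
A ball in $\R^4$, deprived of finitely many well-chosen Lagrangian planes, embeds symplectically into any given connected symplectic $4$-manifold of larger volume.
\end{thm*}

Its proof compares polarizations of the source and of the target, and uses that in this dimension they are surfaces. We show here that the statement is an instance of a general $h$-principle, in which the dimension and the source are arbitrary.

We need two definitions. A smooth embedding $f:(M,\om)\to(N,\om_N)$ between symplectic manifolds of the same dimension is \emph{formally symplectic} if $f^*\om_N$ is cohomologous to $\om$, and homotopic to $\om$ through non-degenerate $2$-forms. A subset of a symplectic $2n$-manifold is a \emph{Lagrangian set} if it is contained in a finite union of embedded Lagrangian submanifolds, which need not be closed or connected. Such a set has Hausdorff dimension at most $n$.

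\begin{thm}\label{t:hp}
Let $(M,\om)$ be a compact connected symplectic manifold with non-empty boundary, and $(N,\om_N)$ a connected symplectic manifold of the same dimension, with $\vol M<\vol N$. Let $f:M\to N$ be a formally symplectic embedding. Then there exist a compact Lagrangian set $\Gamma\subset M$ and a symplectic embedding
$$
\phi:(M\setminus\Gamma,\om)\hookrightarrow(N,\om_N),
$$
whose restriction to every compact subset is smoothly isotopic to $f$.
\end{thm}

No convexity, exactness or rationality is assumed. In short:
\begin{center}
{\it Off a Lagrangian barrier, only topology and volume obstruct embeddings.}
\end{center}
The theorem also applies to the comparison of two forms on a closed manifold.

\begin{cor}\label{c:closed}
Let $\om_0,\om_1$ be cohomologous symplectic forms on a closed connected manifold $M$, homotopic through non-degenerate $2$-forms. Let $B\subset M$ be the interior of an embedded closed ball, however small. There is a compact Lagrangian set $\Gamma$ such that $(M\setminus(B\cup\Gamma),\om_0)$ embeds symplectically into $(M,\om_1)$.
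\end{cor}

Indeed, the inclusion $(M\setminus B,\om_0)\to(M,\om_1)$ satisfies the assumptions of theorem \ref{t:hp}. We deduce theorem \ref{t:hp} from the following statement, which takes place in one symplectic manifold and is the main content of the paper.

\begin{thm}\label{t:iso}
Let $(W,\om)$ be a symplectic manifold, $K\subset W$ a compact set and $U\subset W$ a connected open set, with $\vol K<\vol U$. Assume that a compactly supported smooth isotopy of $W$ takes $K$ into $U$. Then there exist an open neighbourhood $K'$ of $K$, a Lagrangian set $\Gamma$ closed in $K'$, and a symplectic embedding
$$
\phi:K'\setminus\Gamma\hookrightarrow U
$$
that coincides on every compact subset with a compactly supported Hamiltonian diffeomorphism of $W$.
\end{thm}

Several earlier results gain flexibility by giving up part of the manifold. Katok \cite{katok} showed that a Hamiltonian diffeomorphism takes $K$ into $U$ up to a set of arbitrarily small \emph{volume}. Theorem \ref{t:iso} replaces this exceptional set by one of half dimension, and we recall in section \ref{s:examples} why a smaller dimension is impossible. Haim-Kislev, Hind and Ostrover \cite{hho} found barriers made of symplectic subspaces of codimension two in balls of any dimension. For the existence of symplectic \emph{structures}, Eliashberg and Murphy \cite{elmu} proved an $h$-principle that allows one conical singularity. Theorem \ref{t:hp} has the same flavour, but it concerns embeddings and its proof is unrelated.

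In one respect our conclusion is weaker than that of \cite{opsc}. The set $\Gamma$ is not explicit. It consists of finitely many strata, each of which may accumulate on the previous ones, and we do not prove that it is a finite complex. We also do not treat closed sources without removing a ball. This leaves open:

\begin{question*}
Can $\Gamma$ be taken to be a finite Lagrangian CW-complex, or even a finite disjoint union of Lagrangian discs?
\end{question*}

\paragraph{\bf Organization of the paper.}
Section \ref{s:examples} confronts the theorems with classical rigidity results, and section \ref{s:idea} outlines the argument. Section \ref{s:tech} contains elementary lemmas. The local construction, which is the only place where something is removed, occupies section \ref{s:door}. Section \ref{s:trade} uses it to move the boundary of a domain, and section \ref{s:proof} concludes.\medskip

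\paragraph{\bf Notation and convention.}
\begin{itemize}
\item Manifolds have no boundary unless stated otherwise, and symplectic ones have dimension $2n\geq2$. Volumes are computed with $\om^n/n!$ and may be infinite. A \emph{domain} is a compact submanifold of codimension $0$ with smooth boundary.
\item $\Ham(W)$ is the group of time-one maps of compactly supported Hamiltonians, with the convention $\iota_{X_H}\om=dH$.
\item On $\C^n$ we write $z_1=(q,p)$, $z_i=(q_i,p_i)$ for $i\geq2$, and $y=(z_2,\dots,z_n)$. The symplectic form is $dq\wedge dp+\sum dq_i\wedge dp_i$. We think of $p$ as the height.
\item $Q(r):=(-r,r)^{2n-1}$ is a cube in the variables $(q,y)$, and $I\times Q(r)$ stands for $\{p\in I,\ (q,y)\in Q(r)\}$.
\item A \emph{cut-off from $a$ to $b$} is a smooth function $\R^m\to[0,1]$, equal to $1$ on $[-a,a]^m$ and compactly supported in $(-b,b)^m$. When $m=0$ it is the constant $1$.
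\end{itemize}

\section{Examples}\label{s:examples}

\paragraph{\bf Illustration of theorem \ref{t:hp}.}
Non-degenerate $2$-forms on a ball that induce the same orientation are homotopic. Hence a closed ball carrying \emph{any} symplectic form embeds, off a Lagrangian set, into every connected symplectic manifold of larger volume. This covers the exotic forms that admit a closed exact Lagrangian submanifold, although these balls embed into no standard $\R^{2n}$ \cite{gromov2}.

Let $\xi_0,\xi_1$ be cooriented contact structures on a closed connected manifold $P$, homotopic as almost contact structures. Any piece $[a,b]\times P$ of the symplectization of $\xi_0$ embeds, off a Lagrangian set, into any open piece of larger volume of the symplectization of $\xi_1$. One may take for $\xi_1$ a prequantization bundle and for $\xi_0$ an overtwisted structure in the same formal class.

Finally, McDuff \cite{mcduff} constructed cohomologous symplectic forms on a closed manifold which are deformation equivalent but not isotopic. Corollary \ref{c:closed} applies to them.\medskip

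\paragraph{\bf Illustration of theorem \ref{t:iso}.}
In $W=\C^n$ the topological assumption is void. So every compact set goes, off a Lagrangian set, into every connected open set of larger volume. In particular all packing obstructions other than the volume disappear. Taking for $W$ the complement of a hyperplane pierced by a small hole, we see that a large ball deprived of a Lagrangian set crosses the hole, by a Hamiltonian isotopy on each compact subset. In an arbitrary manifold, a compact set that can be smoothly isotoped into a connected open set of larger volume, disjoint from it, can be displaced off a Lagrangian set.\medskip

\paragraph{\bf The dimension of $\Gamma$ is optimal.}
Let $n\geq2$. Swoboda and Ziltener \cite{swzi} found a compact set in the closed ball of radius $\sqrt2$, made of a Lagrangian submanifold and a smooth image of $S^2$, that does not embed into the cylinder of radius $1$. By \cite{guzi}, arbitrarily small translates of this set avoid any given set of zero $n$-dimensional Hausdorff measure. When $M$ is the ball of radius $2$ and $N$ is this cylinder, the set $\Gamma$ must therefore have positive $n$-dimensional measure.

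\section{Idea of proof}\label{s:idea}

Think of a domain $D$ as filled with material, and of its complement as empty. A Hamiltonian flow moves $\partial D$ with a normal speed that is a derivative along the characteristics of $\partial D$. To first order, it can thus only trade volume along these characteristics. We want to trade volume between two arbitrary points $a,b\in\partial D$.

Near $a$, we enlarge the domain slightly so that it swallows a thin empty box, the \emph{bubble}. A Hamiltonian isotopy carries the bubble through the material, and brings it just below the boundary near $b$. There it is separated from the outside by a thin wall. If we could pierce this wall over almost the whole bubble, the domain would have gained a bump at $a$ and lost a bump of almost the same volume at $b$.

No isotopy pierces a wall, and this is where we remove something: the product of an arc crossing the wall with $n-1$ fine planar grids. Products of grids are the barriers of \cite{opsc}. After a stretching, every point of the wall has at least one coordinate $z_i$ inside a small cell. We treat these coordinates in turn. The cells are lifted to a free level above the wall, then slid aside. Small cells can be translated by a $C^0$-small Hamiltonian, so the sliding can be confined to this level at almost no cost. Using a spare direction to let sheets pass over each other is the idea of symplectic folding \cite{lamc,schlenk,guth}.

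A duality argument, of the kind introduced by Sullivan \cite{sullivan}, then shows that these trades generate all the motions of $\partial D$ that increase the volume. This gives theorem \ref{t:iso}. For theorem \ref{t:hp}, Gromov's $h$-principle joins $\om$ to $f^*\om_N$ by a path of cohomologous symplectic forms. Moser's method fails only because its flow exits through the boundary, and theorem \ref{t:iso} pushes back what exits.

\section{Technical preliminaries}\label{s:tech}

\subsection{Embeddings off a Lagrangian set.}

\begin{definition}
For open subsets $U,V$ of a symplectic manifold $W$, we write $U\preceq V$ if there exist a Lagrangian set $\Gamma$, closed in $U$, and a symplectic embedding $\phi:U\setminus\Gamma\to V$ that coincides on each compact subset with an element of $\Ham(W)$.
\end{definition}

Inclusion implies $\preceq$, and this relation is transitive. Indeed, if $(\Gamma_1,\phi_1)$ and $(\Gamma_2,\phi_2)$ realize $U\preceq V$ and $V\preceq V'$, then $\phi_2\circ\phi_1$ is defined off $\Gamma_1\cup\phi_1^{-1}(\Gamma_2)$. This set is closed in $U$. It is a Lagrangian set, because $\phi_1$ is a symplectomorphism between open sets. The same argument composes embeddings off Lagrangian sets between different manifolds.

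The next lemma is a standard limiting argument, compare \cite{pevu}.

\begin{lemma}\label{l:limit}
Let $U,V\subset W$ be open, and let $(\Phi_\delta)_{0<\delta<\delta_0}$ be a Hamiltonian isotopy in $\Ham(W)$. Assume that every compact $K\subset U$ satisfies $\Phi_\delta(K)\subset V$ for all small enough $\delta$. Then there is a symplectic embedding $U\to V$ that coincides on each compact subset with an element of $\Ham(W)$.
\end{lemma}

\noindent{\it Proof:} Exhaust $U$ by compact sets $K_j\subset\Int K_{j+1}$. Choose a decreasing sequence $\delta_j$ with $\Phi_\delta(K_j)\subset V$ for $\delta\leq\delta_j$. As $\delta$ goes from $\delta_j$ to $\delta_{j+1}$, the sets $\Phi_\delta(K_j)$ sweep a compact subset of $V$. Cutting off the Hamiltonian of the isotopy near this subset, we get $\Psi_j\in\Ham(V)$ with $\Psi_j\Phi_{\delta_j}=\Phi_{\delta_{j+1}}$ on $K_j$. The maps $\phi_j:=\Psi_1^{-1}\cdots\Psi_{j-1}^{-1}\Phi_{\delta_j}$ satisfy $\phi_j(K_j)\subset V$, and $\phi_{j+1}=\phi_j$ on $K_j$. Their limit is the required embedding.\cqfd

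\subsection{Product Hamiltonians.}\label{s:prod}
On a product of symplectic manifolds, let $H=f_1\cdots f_k$, where $f_j$ is a function on the $j$-th factor. Each $f_j$ is preserved by the flow of $H$, and the $j$-th component moves with velocity $(\prod_{l\neq j}f_l)X_{f_j}$. If $f_j$ takes values in $[0,1]$, then $df_j=0$ wherever $f_j=1$. So the set $\{f_j=1\}$ is invariant and the $j$-th component is at rest there. This last point remains true when the other factors depend on time. We use these remarks constantly in section \ref{s:door}.

\subsection{Charts adapted to a function.}

\begin{lemma}\label{l:chart}
Let $u$ be a smooth function, and $a$ a point with $u(a)=0$ and $du(a)\neq0$. For all small $\rho_0>0$, and all $v$ in a $C^\infty$-neighbourhood of $u$, there are symplectic embeddings
$$
\kappa^v:[-\rho_0,\rho_0]\times\overline{Q(\rho_0)}\longrightarrow W,
$$
depending smoothly on $v$, such that $v\circ\kappa^v=p$ and $\kappa^u(0)=a$.
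\end{lemma}

\noindent{\it Proof:} Take Darboux coordinates centered at $a$ with $du(a)=dp$. Near $a$, the pair $(v,y)$ is a coordinate system on the hyperplane $\{q=0\}$, to which $X_v$ is transverse. Let $\kappa^v(q,p,y)$ be the image, under the time-$q$ flow of $v$, of the point of this hyperplane with $(v,y)$-coordinates $(p,y)$. The form $\kappa^{v*}\om$ is invariant under $\partial_q$, its contraction with $\partial_q$ is $dp$, and it restricts to $\sum dq_i\wedge dp_i$ on $\{q=0\}$. It is therefore the standard form.\cqfd

\subsection{Adjusting volumes.}

\begin{lemma}\label{l:vol}
Let $D$ be a connected domain with non-empty boundary in a connected oriented manifold $W$. Let $(\Omega_t)_{t\in[0,1]}$ be a smooth family of volume forms, and $\nu$ a smooth function with $0<\nu(t)<\int_W\Omega_t$. There exist a compactly supported flow $(\psi^s)_{s\in\R}$ and a smooth function $s(t)$ such that
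$$
\int_{\psi^{s(t)}(D)}\Omega_t=\nu(t),
$$
and $s(t)=0$ whenever $\int_D\Omega_t=\nu(t)$.
\end{lemma}

\noindent{\it Proof:} Choose a connected domain $W_0$, containing $D$ in its interior, with $\int_{W_0}\Omega_t>\nu(t)$ for all $t$. Choose a Morse function on $W_0$ that is maximal and regular on $\partial W_0$, has $D$ as a regular sublevel set, and has no interior local maximum in $D$ and no local minimum outside $D$. This is possible because $D$ and every component of $W_0\setminus\Int D$ meet $\partial D$. Multiply its gradient by a function that is positive on $\Int W_0$ and flat along $\partial W_0$, and let $\psi^s$ be the resulting flow.

The vector field points outward along the boundary of each $\psi^s(D)$. The points that lie in all the $\psi^s(D)$ form the stable manifolds of the critical points in $D$. The points of $\Int W_0$ that lie in none of them form the unstable manifolds of the other critical points. All these manifolds have positive codimension. Thus $s\mapsto\int_{\psi^s(D)}\Omega_t$ is a diffeomorphism from $\R$ onto $(0,\int_{W_0}\Omega_t)$, and the implicit function theorem provides $s(t)$.\cqfd

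\section{Opening a door in a wall.}\label{s:door}

In the following statement, $F$ is a half-space with a bubble lying at depth $h$ below its boundary.

\begin{proposition}\label{p:door}
Let $0<r'<r$ and $\eta>0$, and put $\cb:=(-\eta,\eta)\times Q(5r)$. There exist $h\in(0,\eta)$, a compact set $\Lambda\subset\cb$ contained in finitely many affine Lagrangian planes, and a smooth family $(\Phi_\delta)_{0<\delta<\delta_0}$ in $\Ham(\cb)$ with the following property. Let
$$
F:=\{p\leq0\}\setminus\big((-\eta,-h)\times Q(r)\big).
$$
For every compact set $K\subset F\setminus\Lambda$ and all small enough $\delta$,
$$
\Phi_\delta(K)\cap\big((-\eta,\eta)\times\overline{Q(r')}\big)=\emptyset.
$$
\end{proposition}

Since $H^1_c(\cb)=0$, such a family is a Hamiltonian isotopy. It is essential that $\Lambda$ does not depend on $K$.\medskip

\noindent{\it Proof:} We first fix the data that do not depend on $\delta$, in the following order. The index $i$ runs from $2$ to $n$, and up to $n+1$ for $r_i$ and $d_i$.
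\begin{itemize}
\item Put $\gamma:=(r-r')/(3n)$ and $r_i:=r-(3i-5)\gamma$. Then $r_2<r$, $r_{i+1}=r_i-3\gamma$ and $r_{n+1}>r'$. Let $\zeta(p)$ be a cut-off from $\eta/2$ to $\eta$.
\item Let $e$ be an even smooth function, compactly supported in $(-r,r)$, with $0\leq e<1$ and $\int_0^re=r_2$. Put $c:=1-\max e>0$.
\item Let $k_i(q):=-q\,\theta_i(q)$, where $\theta_i$ is a cut-off from $r_i-\gamma$ to $r_i$ with $q\theta_i'(q)\leq0$. Then $k_i'\geq-1$, with equality for $|q|\leq r_i-\gamma$. Let $C\geq1$ bound all the $|k_i'|$.
\item Put $d_i:=5^{i-2}h/c$, where $h>0$ is so small that $4Cd_{n+1}<\eta/2$.
\item Let $m_i(q,p)$ take values in $[0,1]$, equal $1$ on $\{|q|\leq r_i-2\gamma,\ 2d_i\leq p\leq4d_i\}$, and be compactly supported in $\{|q|<r_i-\gamma,\ d_i<p<5d_i\}$.
\item Choose a mesh $0<\ell<\gamma$ with $3r\ell\max|\nabla m_i|<\gamma$ for all $i$. Put $\delta_0:=\ell/4$.
\end{itemize}
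Let $G\subset[-r,r]^2$ be the set of points with at least one coordinate in $\ell\Z$, and
$$
\Lambda:=\{q=0,\ -h\leq p\leq0\}\times G^{n-1}.
$$
This set lies in finitely many products of $n$ lines, which are Lagrangian.

We call \emph{cells} the open squares of side $\ell$ with vertices in $\ell\Z^2$. Let $A_\delta\subset\R^2$ be the set of points both of whose coordinates are at distance at least $\delta$ from $\ell\Z$. It meets each cell in a closed square, its \emph{core}. Fix a compact set $K\subset F\setminus\Lambda$. By compactness, the following holds for all small $\delta$, and we assume it from now on:
\begin{equation}\label{e:start}
\begin{array}{c}
\text{every point of $K$ with $|q|\leq\delta$, $-h\leq p\leq0$ and $y\in[-r,r]^{2n-2}$}\\
\text{has $z_j\in A_\delta$ for some $j\geq2$.}
\end{array}
\end{equation}

The map $\Phi_\delta$ will be a composition of time-one maps of Hamiltonians that are compactly supported in $\cb$, smooth in $\delta$ and independent of $K$. Among the successive images of $K$ there will be sets $K_2,\dots,K_{n+1}$ such that:
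\begin{itemize}
\item[$(a_i)$] $K_i\subset\{p\leq d_i\}$;
\item[$(b_i)$] every point of $K_i\cap\big((-\eta,\eta)\times\overline{Q(r_i)}\big)$ has $p\geq-d_i$, and has $z_j\in A_\delta$ for some $j$ with $i\leq j\leq n$.
\end{itemize}
Since $(b_{n+1})$ says that this intersection is empty, the proposition follows.\medskip

\noindent\underline{Step 1: stretching.} Let $\varphi\geq0$ be an even smooth function, compactly supported in $(-1,1)$, with $\int_0^1\varphi=1$. Put
$$
g(q):=q+\int_0^q\Big(\frac{r_2}{\delta}\,\varphi\big(\frac x\delta\big)-e(x)\Big)dx.
$$
This is an odd diffeomorphism of $\R$, compactly supported in $(-r,r)$, with $g'\geq c$ and $g(\delta)\geq r_2$. The isotopy $g_t:=(1-t)\mathrm{Id}+tg$ also satisfies $g_t'\geq c$. Let $\xi_t$ be its vector field. Its cotangent lift $(q,p)\mapsto(g_t(q),p/g_t'(q))$ is generated by $p\,\xi_t(q)$. Let $K_2$ be the image of $K$ under the time-one map of
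$$
p\,\xi_t(q)\,\zeta(p)\,\chi_0(y),
$$
where $\chi_0$ is a cut-off from $r_2$ to $r$.

This flow preserves $\{p\leq0\}$, whence $(a_2)$. A point considered in $(b_2)$ comes from a point of $K$ with the same $y$, with $|q|<r$ and with $|p|<\eta$. By definition of $F$, the latter point has $-h\leq p\leq0$. As $h/c<\eta/2$, it follows the cotangent lift and ends in $\{p\geq-h/c\}$. It ends with $|q|\leq r_2$, so it started with $|q|\leq\delta$. Now \eqref{e:start} gives $(b_2)$.\medskip

Assume next that $K_i$ is constructed, with $2\leq i\leq n$. Write $d:=d_i$ and $\rho_j:=r_i-j\gamma$, so that $\rho_0=r_i$ and $\rho_3=r_{i+1}$. Let $y^*$ gather the coordinates $z_j$ with $j\neq1,i$, and let $|y^*|$ be its sup norm. We call a point \emph{postponed} if it has $z_j\in A_\delta$ for some $j>i$. This property depends only on $y^*$.\medskip

\noindent\underline{Step 2: lifting.} Call \emph{central} the cells whose closure meets $[-\rho_1,\rho_1]^2$. Their closures lie in $(-\rho_0,\rho_0)^2$. Let $\beta_\delta:\R^2\to[0,1]$ be compactly supported in the union of the central cells, equal to $1$ on their cores, and smooth in $\delta$. Let $K_i'$ be the image of $K_i$ under the time-one map of
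$$
3d\,k_i(q)\,\zeta(p)\,\beta_\delta(z_i)\,\chi_1(y^*),
$$
where $\chi_1$ is a cut-off from $\rho_1$ to $\rho_0$.

This Hamiltonian is supported in $(-\eta,\eta)\times Q(r_i)$. By $(a_i)$ and $(b_i)$, the points of $K_i$ in its support have $|p|\leq d$. They stay in $\{|p|\leq4Cd\}$, where $\zeta=1$. Consequently $q$ is constant along their trajectories, and $p$ increases by $-3d\,k_i'\beta_\delta\chi_1\leq3d$. In particular $K_i'\subset\{p\leq4d\}$. Moreover $z_i$ stays in its cell, and does not move if it lies in a core or outside the central cells.

Consider a point of $K_i'$ with $|p|<\eta$, $|q|\leq\rho_1$ and $|y^*|\leq\rho_1$. Its coordinates $q,y^*$ have not changed, and it has risen by exactly $3d\beta_\delta(z_i)$. We claim:
\begin{itemize}
\item[(i)] if $p>d$, then either the point is postponed, or $z_i$ lies in the core of a central cell and $2d\leq p\leq4d$;
\item[(ii)] if $p\leq d$ and $z_i\in[-\rho_1,\rho_1]^2$, then the point is postponed and $p\geq-d$.
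\end{itemize}
In case (i) the point has moved, by $(a_i)$. So it started in the support, where $(b_i)$ applies. If it is not postponed, it started with $z_i\in A_\delta$, hence in the core of a central cell, and it has risen by $3d$. In case (ii) the point started with $z_i\in[-\rho_0,\rho_0]^2$, so $(b_i)$ applies again and gives $p\geq-d$. If it were not postponed, $z_i$ would lie in the core of a central cell, and the point would have risen to $p\geq2d$. This proves the claim.\medskip

\noindent\underline{Step 3: sliding.} Let $\sigma_\delta:\R\to[-\ell,\ell]$ be a smoothed $\ell$-periodic sawtooth function, smooth in $\delta$, with $\sigma_\delta'=1$ at all points at distance at least $\delta$ from $\ell\Z$. Let $\vartheta:\R^2\to[0,1]$ be compactly supported in $(-5r,5r)^2$ and equal to $1$ on $[-r,4r]\times[-r,r]$. The time-one map of $3r\,\sigma_\delta(p_i)\vartheta(z_i)$ translates the cores of the central cells by $3r$ in the $q_i$-direction, hence into $\{q_i\geq2r\}$. Let $K_{i+1}$ be the image of $K_i'$ under the time-one map of
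$$
3r\,\sigma_\delta(p_i)\,\vartheta(z_i)\,m_i(q,p)\,\chi_2(y^*),
$$
where $\chi_2$ is a cut-off from $\rho_2$ to $\rho_1$.

This Hamiltonian is supported in $\{d<p<5d\}$, so $(a_{i+1})$ holds. Its flow moves $(q,p)$ by at most $3r\ell\max|\nabla m_i|<\gamma$. Let $z$ be a point considered in $(b_{i+1})$, and $z'\in K_i'$ its preimage. Then $z'$ has $|p|<\eta$ and $|q|\leq\rho_2$. It has the same $y^*$ as $z$, with $|y^*|\leq\rho_3$.

If $z'$ has $p\leq d$, then $z=z'$, and (ii) shows that $z$ is postponed with $p\geq-d$. If $z'$ has $p>d$, so does $z$, and (i) applies to $z'$. Its second alternative would give $m_i=\chi_2=1$ at $z'$. Then $z$ would have $q_i\geq2r$, which is not the case. So $z'$ and $z$ are postponed. This proves $(b_{i+1})$ and completes the induction.\cqfd

\section{Trading volume along a boundary.}\label{s:trade}

Fix a domain $W_0$ in a symplectic manifold $W$, and a function $u\in C^\infty(W_0)$ that is positive on $\partial W_0$ and has $0$ as a regular value. Assume that $D:=\{u<0\}$ is connected and that $S:=\{u=0\}$ is non-empty. Let $\mu_0$ be the measure on $S$ defined by
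$$
\frac d{d\tau}\Big|_{\tau=0}\vol\{u<\tau w\}=\int_Sw\,d\mu_0,\qquad w\in C^\infty(W_0).
$$
In the charts $\kappa^u$ of lemma \ref{l:chart}, it is the Lebesgue measure of $\{p=0\}$.

\begin{definition}\label{d:adm}
A function $w\in C^\infty(W_0)$ is \emph{admissible} for $u$ if for every $\eps>0$ there exist a $C^\infty$-neighbourhood $\mathcal N$ of $u$ and $\tau_0>0$ such that
$$
\{v<0\}\preceq\{v<\tau(w+\eps)\}\qquad\text{for all }v\in\mathcal N,\ 0<\tau<\tau_0.
$$
\end{definition}

\begin{proposition}\label{p:adm}
Every function $w$ with $\int_Sw\,d\mu_0\geq0$ is admissible.
\end{proposition}

The proof requires two lemmas.

\begin{lemma}\label{l:cone}
The admissible functions form a convex cone that contains the non-negative functions. If admissible functions converge to $w\in C^\infty(W_0)$ uniformly on $S$, then $w$ is admissible.
\end{lemma}

\noindent{\it Proof:} Non-negative functions and positive multiples cause no difficulty. Let $w_1,w_2$ be admissible. For $v$ close to $u$ and $\tau$ small, $v':=v-\tau(w_1+\eps)$ is close to $u$ as well, so
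$$
\{v<0\}\preceq\{v'<0\}\preceq\{v'<\tau(w_2+\eps)\}=\{v<\tau(w_1+w_2+2\eps)\}.
$$
Hence $w_1+w_2$ is admissible. Now let $w'$ be admissible, with $|w'-w|<\eps$ on $S$ and therefore on a neighbourhood of $S$. Outside this neighbourhood $|u|$ is bounded away from $0$. So $\{v<\tau(w'+\eps)\}\subset\{v<\tau(w+2\eps)\}$ for $v$ close to $u$ and $\tau$ small. The last assertion follows.\cqfd

Let $a\neq b$ be two points of $S$. Let $\kappa_a^v,\kappa_b^v$ be charts given by lemma \ref{l:chart} at these points, with the same $\rho_0$ and with disjoint images in $\Int W_0$. We omit the superscript when $v=u$.

\begin{lemma}\label{l:trade}
There exists $\rho>0$ with the following property. Let $Q_a,Q_b$ be two translates of a cube $Q(r)$, with closures in $Q(\rho)$. Let $w_a,w_b$ be smooth functions, supported in the interiors of the images of $\kappa_a$ and $\kappa_b$ respectively, such that
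\begin{itemize}
\item $w_a\geq0$, and $w_a>1$ on $\kappa_a(\{0\}\times\overline{Q_a})$;
\item $0\leq w_b\leq1$, and $S\cap\supp w_b\subset\kappa_b(\{0\}\times Q_b)$.
\end{itemize}
Then $w_a-w_b$ is admissible.
\end{lemma}

\noindent{\it Proof:} Let $T$ be the translation by $-\rho_0/2$ in the $p$-direction. Since $D$ and the linear symplectic group are connected, the germs at $0$ of $\kappa_aT$ and $\kappa_bT$ are joined by a path of germs of Darboux charts of $D$. So we can fix $\rho<\rho_0/10$ such that the restrictions of these two maps to $P:=[-\rho,\rho]\times\overline{Q(\rho)}$ are isotopic through symplectic embeddings of $P$ into $D$. For $v$ close to $u$, the same holds for $\kappa_a^vT$ and $\kappa_b^vT$ in $\{v<0\}$: it suffices to concatenate with the charts of the functions $(1-t)u+tv$.

Choose an open cube $Q_b'$, concentric with $Q_b$ and of half-side $r'<r$, such that $S\cap\supp w_b\subset\kappa_b(\{0\}\times Q_b')$. For $v$ close to $u$ and $\tau<\rho$ small, we then have:
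\begin{itemize}
\item $w_a>1$ on the closed box $B:=\kappa_a^v([0,\tau]\times\overline{Q_a})$;
\item $w_a=0$ on the image of $\kappa_b^v$;
\item $\supp w_b\cap\{|v|\leq\tau\}\subset\kappa_b^v([-\tau,\tau]\times Q_b')$.
\end{itemize}
Fix such $v$ and $\tau$, and let $\eps\in(0,1)$. Apply proposition \ref{p:door} to $r'$, $r$ and $\eta:=\eps\tau$. We center its objects at the center of $Q_b$ and carry them to $W$ by $\kappa_b^v$, which is possible because $6\rho<\rho_0$. This gives $h$, $\cb$, $\Lambda$ and $\Phi_\delta$.\medskip

\noindent\underline{Step 1: moving the bubble.} Put $D^+:=\{v<\tau w_a\}$. This open set contains $\{v<0\}$ and $B$, which are disjoint. In the chart $\kappa_b^v$ it reads $\{p<0\}$. We move $B$ inside $D^+$ through symplectic embeddings, as follows. We translate it down by $\rho_0/2$ in the first chart, carry it to the second chart by the isotopy of $P$, and translate it there, first horizontally and then upwards, until it becomes
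$$
B':=\kappa_b^v\big([-\tau-h,-h]\times\overline{Q_b}\big).
$$
As $B$ is contractible, this isotopy extends to a Hamiltonian isotopy with compact support in $D^+$. Its time-one map takes $\{v<0\}$ into $D^+\setminus B'$. Thus
$$
\{v<0\}\preceq D^+\setminus B'.
$$

\noindent\underline{Step 2: opening it.} Consider the open set
$$
V:=(D^+\cup\cb)\setminus\kappa_b^v\big([-\tau,\eta]\times\overline{Q_b'}\big),
$$
and let $K$ be a compact subset of $D^+\setminus(B'\cup\Lambda)$. Since $h<\eta<\tau$, the set $K\cap\overline\cb$ lies in the set $F$ of proposition \ref{p:door}. So for small $\delta$, $\Phi_\delta(K)$ avoids the part $\{|p|<\eta\}$ of the box removed in $V$. The remaining parts of this box lie outside $\cb$, where $\Phi_\delta$ is the identity. They are disjoint from $K$, because the part $\{p\leq-\eta\}$ lies in $B'$ and the part $\{p=\eta\}$ lies outside $D^+$. Hence $\Phi_\delta(K)\subset V$ for all small $\delta$. By lemma \ref{l:limit},
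$$
D^+\setminus B'\preceq V.
$$

It remains to check that $V\subset\{v<\tau(w_a-w_b+\eps)\}$. Off $\supp w_b$ this is clear, since $v<\tau w_a$ on $D^+$ and $v<\eps\tau$ on $\cb$. At a point of $V\cap\supp w_b$, we have $w_a=0$, so $v<\eta$. If we also had $v\geq-\tau$, the point would lie in the removed box. Therefore $v<-\tau\leq-\tau w_b$, as required.\cqfd

\noindent{\it Proof of proposition \ref{p:adm}:} Assume that some $w$ with $\int_Sw\,d\mu_0\geq0$ is not admissible. By lemma \ref{l:cone}, $w|_S$ lies outside the closure in $C^0(S)$ of the convex cone of restrictions of admissible functions. By the Hahn--Banach and Riesz theorems, there is a finite signed measure $\mu$ on $S$ with $\int w\,d\mu<0$, whose integral on every admissible function is non-negative. In particular $\mu$ is a non-negative measure.

Let $a\neq b$ be points of $S$, and let $\mu_a,\mu_b$ be the pull-backs of $\mu$ to $Q(\rho)$ by the two charts. Take $\rho$ small enough for lemma \ref{l:trade} to hold for both orderings of $a$ and $b$. Letting $w_a$ and $w_b$ approach characteristic functions, we get
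$$
\mu_a(\overline{Q_a})\geq\mu_b(Q_b)\qquad\text{and}\qquad\mu_b(\overline{Q_b})\geq\mu_a(Q_a)
$$
for all pairs of cubes as in that lemma. Fix $r<\rho/2$. For almost every $x$, the boundary of $x+Q(r)$ is negligible for both measures. Hence the two functions
$$
x\longmapsto\frac{\mu_a(x+Q(r))}{(2r)^{2n-1}},\qquad x\longmapsto\frac{\mu_b(x+Q(r))}{(2r)^{2n-1}}
$$
are equal to one and the same constant, almost everywhere on $Q(\rho/2)$. They converge weakly to $\mu_a$ and $\mu_b$ as $r\to0$. So on $Q(\rho/2)$, both measures are the same multiple of the Lebesgue measure.

Since $a$ and $b$ are arbitrary, $\mu=\lambda\mu_0$ for a constant $\lambda\geq0$. Then $\int w\,d\mu\geq0$, a contradiction.\cqfd

\begin{corollary}\label{c:path}
Let $D$ be a connected domain with non-empty boundary in $W$, and $(F_t)_{t\in[0,1]}$ a compactly supported isotopy with $\frac d{dt}\vol F_t(D)>0$. Then $\Int F_0(D)\preceq\Int F_1(D)$.
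\end{corollary}

\noindent{\it Proof:} Let $W_0$ be a domain whose interior contains $D$ and the support of the isotopy. Let $u$ be a function on $W_0$, with regular value $0$, such that $D=\{u\leq0\}$. Put $u_t:=u\circ F_t^{-1}$ and $w_t:=-\partial_tu_t$. Fix $t_0\in[0,1]$. The derivative of the volume at $t_0$ is the integral of $w_{t_0}$ against the measure $\mu_0$ associated with $u_{t_0}$. By proposition \ref{p:adm}, $w_{t_0}-2\eps$ is thus admissible for $u_{t_0}$, for some $\eps>0$. For $t$ close to $t_0$ and $\tau>0$ small, we have $u_{t+\tau}\leq u_t-\tau(w_{t_0}-\eps)$, whence
$$
\{u_t<0\}\preceq\{u_t<\tau(w_{t_0}-\eps)\}\subset\{u_{t+\tau}<0\}.
$$
We conclude by compactness of $[0,1]$ and transitivity.\cqfd

\section{Proof of theorems \ref{t:hp} and \ref{t:iso}.}\label{s:proof}

\noindent{\it Proof of theorem \ref{t:iso}:} We may assume that $W$ is connected. Let $f_t$ be the given isotopy, with $f_0=\mathrm{Id}$. Take a thin neighbourhood of $K$ and join its components by thin tubes inside the connected open set $f_1^{-1}(U)$. We get a connected domain $D\subset f_1^{-1}(U)$ with $K\subset\Int D$ and $\vol D<\vol U$. In particular $D\neq W$, so $\partial D\neq\emptyset$.

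Apply lemma \ref{l:vol} to $f_1(D)$ in $U$. After composing $f_t$ with an isotopy supported in $U$, we may assume that
$$
\vol D<\vol f_1(D)<\vol U.
$$
Apply the lemma again in $W$, to $D$, to the forms $\Omega_t:=f_t^*\om^n/n!$ and to the affine function $\nu$ that goes from $\vol D$ to $\vol f_1(D)$. The isotopy $F_t:=f_t\circ\psi^{s(t)}$ starts at the identity, ends at $f_1$, and satisfies $\vol F_t(D)=\nu(t)$. By corollary \ref{c:path}, $\Int D\preceq\Int f_1(D)\subset U$. This is the assertion, with $K':=\Int D$.\cqfd

For theorem \ref{t:hp} we use Gromov's $h$-principle for symplectic forms (\cite{gromov1}, see \cite[Section 10.2]{elmi}). It states that on a connected non-compact manifold, two cohomologous symplectic forms which are homotopic through non-degenerate $2$-forms are joined by a smooth path $\om_t=\om_0+d\alpha_t$ of symplectic forms.\medskip

\noindent{\it Proof of theorem \ref{t:hp}:} Attaching a thin collar to $M$ preserves the assumptions. It is therefore enough to embed $\Int M$ off a Lagrangian set closed in $\Int M$: applying this to the enlarged manifold and restricting gives the theorem. By lemma \ref{l:vol}, we may assume after an isotopy of $f$ that $\vol f(M)>\vol M$. Extend $\om$ and $f$ to the manifold $M^+$ obtained by attaching a thin open collar to $M$. Gromov's theorem provides a path $\om_t=\om_0+d\alpha_t$ of symplectic forms on $M^+$, from $\om_0=\om$ to $\om_1=f^*\om_N$.\medskip

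\noindent\underline{Step 1: making room.} Pick $x\in M^+\setminus M$. Using a smooth family of Darboux charts at $x$, we pull back the $\om_t$ by diffeomorphisms supported near $x$, so that they all become standard in one fixed chart centered at $x$. The forms on $M$ are unchanged. The $\alpha_t$ are then closed near $x$, and we may assume that they vanish there.

Let $M'\subset M^+$ be a connected domain that contains $M$ in its interior and coincides with $\{p\leq0\}$ near $x$. Glue the half-space $\{p>0\}\subset\C^n$ to $\Int M'$ along a small open disc of $\{p=0\}$ centered at $x$, and call $W$ the result. The forms $\om_t=\om_0+d\alpha_t$ extend to $W$ by the standard form, and each of them has infinite volume. Shrinking the half-space gives a smooth embedding $W\to M^+$ which is the identity on $M$.

By lemma \ref{l:vol}, there is a smooth family of domains $D_t=\psi^{s(t)}(M)\subset W$, with $D_0=D_1=M$, such that the $\om_t$-volume of $D_t$ increases strictly with $t$.\medskip

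\noindent\underline{Step 2: Moser's method.} Define $Z_t$ by $\iota_{Z_t}\om_t=-\dot\alpha_t$, and cut it off outside a compact neighbourhood of $\bigcup_tD_t$. Let $0=t_0<\dots<t_k=1$ be a fine enough subdivision. The flow $\Theta_j$ of this vector field from time $t_j$ to time $t_{j+1}$ satisfies $\Theta_j^*\om_{t_{j+1}}=\om_{t_j}$ near $D_{t_j}$.

In $(W,\om_{t_{j+1}})$, the compact set $\Theta_j(D_{t_j})$ has smaller volume than the connected open set $\Int D_{t_{j+1}}$, and it can be smoothly isotoped into it. By theorem \ref{t:iso}, $(\Int D_{t_j},\om_{t_j})$ embeds symplectically into $(\Int D_{t_{j+1}},\om_{t_{j+1}})$, off a relatively closed Lagrangian set. Composing these $k$ embeddings, we get a Lagrangian set $\Gamma$, closed in $\Int M$, and a symplectic embedding
$$
\phi_0:(\Int M\setminus\Gamma,\om)\hookrightarrow(\Int M,f^*\om_N).
$$
We put $\phi:=f\circ\phi_0$. On each compact subset, $\phi_0$ coincides with a diffeomorphism of $W$ isotopic to the identity. Transporting this isotopy by $W\to M^+$, and then by $f$, shows that $\phi$ is isotopic to $f$ on this subset.\cqfd

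\end{document}
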